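\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Pointwise characteristic factors for the multiterm\\ return times theorem beyond duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assani and Presser showed that the Host-Kra-Ziegler factors are pointwise characteristic for the multiterm return times averages of bounded functions. We prove this, together with the convergence of the averages, for functions in $L^{p_i}$ whenever all $p_i>1$ and $\sum 1/p_i<2$. For two terms this covers all $p,q>1$, where the best earlier range was $1/p+1/q<3/2$. We also show that both endpoints fail, and so determine every pair $(L^p,L^q)$ for which the return times theorem holds.
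\end{abstract}

\section{Introduction}

The return times theorem of J. Bourgain \cite{Bo} says that almost every orbit of a bounded function is a good weight for the pointwise ergodic theorem in every other system. D. Rudolph \cite{Ru} extended it to the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^N f(T^nx)\,g_1(S_1^ny_1)\cdots g_k(S_k^ny_k).
\end{equation}
By a system we mean an invertible measure preserving transformation of a Lebesgue probability space. We also write $(Y_0,\nu_0,S_0)$, $g_0$, $y_0$ for $(X,\mu,T)$, $f$, $x$. Each system may be chosen after the preceding points are known, and we describe this in the terminology of \cite{ZK}.

\begin{defn}
A statement holds \textbf{universally almost everywhere} (u.a.e.) for $g_i\in L^{p_i}$ if for every system $Y_0$ and every $g_0\in L^{p_0}(\nu_0)$ there is a set of full measure of $y_0$ such that, for every system $Y_1$ and every $g_1\in L^{p_1}(\nu_1)$, there is a set of full measure of $y_1$ such that \ldots\ for every system $Y_k$ and every $g_k\in L^{p_k}(\nu_k)$ the statement is true for $\nu_k$-a.e.\ $y_k$.
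\end{defn}

Countably many u.a.e.\ statements hold simultaneously u.a.e., since the sets can be intersected at each stage.

Let $\cZ_k$ be the $k$-step factor of B. Host, B. Kra \cite{HK} and T. Ziegler \cite{Zi}. The next theorem collects what is known for bounded functions. Part (a) is due to D. Rudolph \cite{Ru}, part (b) is the main result of I. Assani and K. Presser \cite[Theorem 4]{AP}, and part (c) is due to P. Zorin-Kranich \cite[Theorem 1.3]{ZK}.

\begin{theo}\label{known}
Let $k\ge1$, let $T$ be ergodic, and let $f,g_1,\dots,g_k$ be bounded. The following hold u.a.e.
\begin{itemize}
\item[(a)] The averages \eqref{avg} converge.
\item[(b)] The limit is $0$ if $\E(f|\cZ_k)=0$. In other words, $\cZ_k$ is pointwise characteristic.
\item[(c)] If all the systems are ergodic, the limit is also $0$ if $\E(g_i|\cZ_{k+1-i})=0$ for some $1\le i\le k$.
\end{itemize}
\end{theo}

H\"older's inequality extends Theorem \ref{known} to the duality range $\sum 1/p_i\le1$. I. Assani asked whether this duality can be broken; see the survey \cite{APs}.

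\begin{defn}
The return times theorem \textbf{holds for the pair} $(L^p,L^q)$ if, for $k=1$ and ergodic $T$, the averages \eqref{avg} converge u.a.e.\ for $f\in L^p$ and $g_1\in L^q$. The same terminology applies to other spaces of functions.
\end{defn}

I. Assani, Z. Buczolich and R. D. Mauldin \cite{ABM} showed that the theorem fails for $(L^1,L^1)$. C. Demeter, M. Lacey, T. Tao and C. Thiele \cite{DLTT} proved it for $p>1$, $q\ge2$. C. Demeter \cite{De} then reached all $p,q>1$ with $1/p+1/q<3/2$. He asked for the exact range, and observed that the model sums in his proof are unbounded beyond $3/2$. Combined with H\"older's inequality, his theorem gives the multiterm range $\sum1/p_i<3/2$, and we know of nothing better. Our first result is the following.

\begin{theo}\label{main}
Let $k\ge1$ and $1<p_0,\dots,p_k\le\infty$, and suppose that
$$\frac1{p_0}+\dots+\frac1{p_k}<2 .$$
Then (a), (b) and (c) of Theorem \ref{known} hold u.a.e.\ for $f\in L^{p_0}$ and $g_i\in L^{p_i}$.
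\end{theo}

For $k=1$ the condition on the sum is automatic, and in this case we can settle the endpoints as well.

\begin{theo}\label{two}
Let $1\le p,q\le\infty$. The return times theorem holds for $(L^p,L^q)$ if and only if
$$\min(p,q)>1\qquad\text{or}\qquad\max(p,q)=\infty .$$
It also holds for the pair $(L\log^7L,\,L\log^7L)$.
\end{theo}

For $k\ge2$ we do not know whether the condition $\sum1/p_i<2$ can be removed. The positive results come from a maximal inequality which loses only logarithms. Put $\varphi(t)=t\log^7(e^7/t)$ and $\varphi(0)=0$. This function is increasing and concave on $[0,1]$. Throughout, $C$ and $c$ denote positive absolute constants.

\begin{theo}\label{max}
For every system $(X,\mu,T)$ and every measurable $f:X\to[0,1]$ there is a function $W_f$ with $\int W_f\,d\mu\le C\varphi(\int f\,d\mu)$ such that, for every $x$, every system $(Y,\nu,S)$ and every measurable $g:Y\to[0,1]$,
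$$\int\sup_N\frac1N\sum_{n=1}^Nf(T^nx)g(S^ny)\,d\nu(y)\le W_f(x)\,\varphi\Big(\int g\,d\nu\Big).$$
\end{theo}

The new step is in Section 2. It uses the positivity of the averages and no Fourier analysis, which is how it avoids the obstruction at $3/2$. We estimate a high moment of the dual function by means of the Fefferman-Stein inequality. Products of dual functions are familiar from B. Green and T. Tao \cite{GT}, and high moments of convolutions from Z. Kelley and R. Meka \cite{KM}. Ordering the factors by scale is the usual proof of the dual form of Doob's inequality.

That argument needs a polynomial bound on the number of scales involved. Section 3 obtains it by a variant of the $L^2$ method of \cite{DLTT}, which in turn rests on the work of J. Bourgain. Section 4 proves the positive results and Section 5 the negative ones. As in \cite{AP}, we use the convergence for bounded functions and do not reprove it.

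\section{The maximal function over a sparse family of scales loses only logarithms}

We work first on the real line. Fix an integer $R\ge2$, on which no constant will depend. A dyadic interval $K$ of length $2^{-j}$ has \emph{level} $j(K)=j$, and $I_j(x)$ is the dyadic interval of level $j$ containing $x$. Let $\cG$ be the class of measurable $g:\R\to[0,1]$ which vanish outside $[0,2)$. Given a measurable $f:[0,1)\to[0,1]$, put
$$A_j(g;x,z)=2^j\int_{I_j(x)}f(u)g(u+z)\,du,\qquad A^*=\max_{0\le j\le R}A_j ,$$
for $x\in[0,1)$ and $g\in\cG$. These functions vanish unless $z\in[-1,2)$, and they depend on $x$ only through $I_R(x)$. Every object that we attach to $x$ will also depend only on $I_R(x)$, so no question of measurability arises. Sections 2 and 3 prove the following estimate.

\begin{prop}\label{model}
Let $0<\alpha,\beta\le1$ and $m=\lceil\log(e^2/\alpha\beta)\rceil$. Suppose that $\int f\le\alpha$, and that for each $x$ we are given $g_x\in\cG$ with $\int g_x\le2\beta$. Then
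$$\int_0^1\!\!\int A^*(g_x;x,z)\,dz\,dx\le C\alpha\beta m^5 .$$
\end{prop}

We keep this notation for the rest of the section. Let $M$ be the centered Hardy-Littlewood maximal operator.

\begin{lemma}\label{FS}
If $0\le h\le1$, $W\ge0$ and $0<\eps<1/2$, then
$$\int W\,Mh\le\eps\int W+C\log(1/\eps)\int h\,MW .$$
In particular $\int_UMh\le\eps|U|+C\log(1/\eps)\int h$ for every interval $U$.
\end{lemma}

\begin{proof}
The inequality of C. Fefferman and E. Stein \cite{FS} states that $\int_{\{Mh>\lambda\}}W\le C\lambda^{-1}\int h\,MW$. Integrate it over $\eps<\lambda<1$ and note that $Mh\le1$.
\end{proof}

The next lemma is the heart of the proof. It handles weights which are products of convolutions, even though $g_x$ depends on $x$.

\begin{lemma}\label{key}
For $1\le i\le n$ let $V_i,Z_i:\R\to[0,1]$ satisfy $\int V_i\le2r_i$ and $\int Z_i\le r_i$, where $r_i>0$, and put
$$w(u)=\prod_{i=1}^n\frac1{r_i}\int V_i(u+z)Z_i(z)\,dz .$$
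Then for every interval $U\subset[0,1)$ and every $0<\eps<1/2$,
$$\int_U\int_{-1}^2M\big(w\,g_x(\cdot+z)\big)(x)\,dz\,dx\le C\beta\log^2(1/\eps)\int w+C2^n\eps\log(1/\eps)|U| .$$
\end{lemma}

\begin{proof}
Give $\R^n$ the measure $dt=\prod dt_i/r_i$, and put $V_t(v)=\prod V_i(v+t_i)$ and $Z_t(z)=\prod Z_i(z+t_i)$. For \emph{every} $u$ and $z$ we have
\begin{equation}\label{rep}
w(u)=\int V_t(u+z)Z_t(z)\,dt,\qquad \int Z_t(z)\,dt\le1,\qquad\int V_t(0)\,dt\le2^n .
\end{equation}
Hence
$$M\big(w\,g_x(\cdot+z)\big)(x)\le\int Z_t(z)\,M(V_tg_x)(x+z)\,dt .$$
For fixed $x$ and $t$ apply Lemma \ref{FS} with $h=V_tg_x$ and $W=(Z_t\one_{[-1,2)})(\cdot-x)$, and then integrate in $t$. This gives
$$\int_{-1}^2M\big(w\,g_x(\cdot+z)\big)(x)\,dz\le3\eps+C\log(1/\eps)\int g_x(v)\int V_t(v)\,MZ_t(v-x)\,dt\,dv .$$
The substitution $t_i\mapsto t_i-v$ shows that the inner integral does not depend on $v$. It equals
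$$H(x)=\int V_t(0)\,MZ_t(-x)\,dt .$$
So $g_x$ integrates out, and the right side is at most $3\eps+C\beta\log(1/\eps)H(x)$. Finally Lemma \ref{FS}, followed by \eqref{rep} with $z=-u$, gives
$$\int_UH\le2^n\eps|U|+C\log(1/\eps)\iint V_t(0)Z_t(-u)\,dt\,du=2^n\eps|U|+C\log(1/\eps)\int w .\qedhere$$
\end{proof}

Powers of the dual function are averages of such weights. This lets us prove Proposition \ref{model} when the scales are drawn from a family of controlled total length.

\begin{lemma}\label{sparse}
For each $x$ let $\cS_x$ be a family of dyadic subintervals of $[-1,2)$, of levels between $0$ and $R$, with $\sum_{K\in\cS_x}|K|\le e^{C_0m}$. Then, with $C$ depending only on $C_0$,
$$\int_0^1\!\!\int\max_{K\in\cS_x,\ z\in K}A_{j(K)}(g_x;x,z)\,dz\,dx\le C\alpha\beta m^5 .$$
\end{lemma}

\begin{proof}
An empty maximum is taken to be $0$. For each $x$ partition $\bigcup\cS_x$ into sets $E_{x,K}\subset K$ on which the maximum is attained at $K$. For a pair $\tau=(x,K)$ with $K\in\cS_x$ put
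$$V_\tau=g_x\one_{K+I_{j(K)}(x)},\qquad\phi_\tau(u)=\frac1{|K|}\int_{E_{x,K}}V_\tau(u+z)\,dz .$$
Then $\int V_\tau\le2|K|$. Moreover, if $z\in K$ and $V_\tau(u+z)\ne0$, then $|u-x|\le2|K|$. Let $d\tau$ be Lebesgue measure in $x$ times counting measure in $K$, and put $\Phi=\int\phi_\tau\,d\tau$. The quantity to be estimated is at most $\int f\Phi$. Write $a_n=\int\Phi^n$. Since $\int\phi_\tau\le2|E_{x,K}|$, we have $a_1\le6$.

Expand $\Phi^{n+1}$ and single out a factor whose interval is shortest. With $\tau_i=(x_i,K_i)$, $w=\prod_{i=1}^n\phi_{\tau_i}$ and $r=\min_{1\le i\le n}|K_i|$, we get
\begin{equation}\label{peel}
a_{n+1}\le(n+1)\int\Big[\int_{|K|\le r}\int w(u)\phi_\tau(u)\,du\,d\tau\Big]d\tau_1\cdots d\tau_n .
\end{equation}
The function $w$ is supported in an interval of length $4r$. So only those $x$ in an interval $U$ of length at most $8r$ contribute to the bracket. For each $x$ the sets $E_{x,K}$ are disjoint, and therefore the bracket is at most
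$$4\int_U\int_{-1}^2M\big(w\,g_x(\cdot+z)\big)(x)\,dz\,dx .$$
By Lemma \ref{key}, with $r_i=|K_i|$, it is at most
$$C\beta\log^2(1/\eps)\int w+C2^n\eps\log(1/\eps)\,r\,\one_{\{w\not\equiv0\}} .$$

To integrate the last term, put $\Omega(u)=\int\one_{\{|u-x|\le3|K|\}}\,d\tau$. If $w(u_0)\ne0$, then every $u\in[u_0,u_0+r]$ satisfies $|u-x_i|\le3|K_i|$ for all $i$. Hence
$$\int r\,\one_{\{w\not\equiv0\}}\,d\tau_1\cdots d\tau_n\le\int\Omega^n .$$
For $h\ge0$ we have $\int h\Omega\le6e^{C_0m}\int_0^1Mh$. The norm of $M$ on $L^{n/(n-1)}$ is at most $Cn$, so $\|\Omega\|_n\le Cne^{C_0m}$ by duality.

Now take $\eps=e^{-C_1m^2}$, with $C_1$ large in terms of $C_0$. Since $\beta\ge e^{-m}$, inequality \eqref{peel} becomes
$$a_{n+1}\le La_n+\beta^m\quad(1\le n<m),\qquad\text{where } L=Cm^5\beta\ge\beta .$$
By induction $a_n\le(n+5)L^{n-1}$ for $n\le m$. As $L^{-1/m}\le e$, this gives $\|\Phi\|_m\le CL$. By H\"older's inequality, $\int f\Phi\le\alpha^{1-1/m}\|\Phi\|_m\le C\alpha L$.
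\end{proof}

\section{A sparse family of scales suffices}

Write $e(t)=e^{2\pi it}$, and let $\sigma(D)$ denote the Fourier multiplier with symbol $\sigma$. Given $x$, let $x_0$ be the left endpoint of $I_R(x)$, and put
$$\sigma_j(\xi)=2^j\int_{I_j(x)}f(u)\,e((u-x_0)\xi)\,du,\qquad0\le j\le R .$$
Then $A_j(g;x,\cdot)=\sigma_j(D)G$, where $G=g(\cdot+x_0)$ has $\|G\|_2\le\sqrt2$. Also
\begin{equation}\label{lip}
|\sigma_j|\le1,\qquad|\sigma_j(\xi)-\sigma_j(\xi')|\le2\pi2^{-j}|\xi-\xi'| .
\end{equation}

We split $\sigma_j$ according to its size. The letters $\delta$ and $\eta$ denote powers of $2$ not exceeding $1/4$. Let $\chi$ be $0$ on $[0,1]$, equal to $1$ on $[2,\infty)$, and linear in between. For $\zeta\in\mathbb C$ put
$$\Psi_\delta(\zeta)=\zeta\,\chi(|\zeta|/\delta),\qquad\psi_\delta=\Psi_\delta-\Psi_{2\delta} .$$
Both functions are $6$-Lipschitz, commute with rotations, and vanish for $|\zeta|\le\delta$. In addition $|\psi_\delta|\le4\delta$, $\psi_\delta$ vanishes for $|\zeta|\ge4\delta$, and
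\begin{equation}\label{split}
\zeta=\Psi_\eta(\zeta)+\sum_{\delta<\eta}\psi_\delta(\zeta).
\end{equation}

\begin{defn}
For a finite sequence $(a_j)$, let $\cN_\lambda(a_j)$ be the largest $n$ for which there are $s_1<t_1\le s_2<\dots\le s_n<t_n$ with $|a_{t_i}-a_{s_i}|>\lambda$ for all $i$. Let $\tau_0$ be the first index, and let $\tau_{i+1}$ be the first $j>\tau_i$ with $|a_j-a_{\tau_i}|>\lambda$. We call $\tau_1,\tau_2,\dots$ the \textbf{$\lambda$-exit times}.
\end{defn}

If there is no $\lambda$-exit time in $(j',j]$, then $|a_j-a_{j'}|\le2\lambda$. So the number of $\lambda$-exit times lies between $\cN_{2\lambda}$ and $\cN_\lambda$. Our first lemma says that a bounded martingale varies little while it is near the origin.

\begin{lemma}\label{jump}
Let $(\psi,\rho)$ be $(\psi_\delta,\delta)$ or $(\Psi_\delta,1)$. Let $(\mu_j)$ be a finite complex martingale with $|\mu_j|\le1$, and let $0<\lambda\le\delta$. Then outside an event of probability at most $\lambda^3$,
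$$\cN_{\lambda/2}(\psi(\mu_j))\le C\rho\lambda^{-2}\log(1/\lambda).$$
\end{lemma}

\begin{proof}
The function $\Gamma(\zeta)=(\rho^2+|\zeta|^2)^{1/2}$ is convex on $\R^2$, and its Hessian is at least $c/\rho$ on the disc $|\zeta|\le5\rho$. We claim that for $|\zeta|,|\zeta'|\le1$,
\begin{equation}\label{breg}
|\psi(\zeta')-\psi(\zeta)|^2\le C\rho\,\big[\Gamma(\zeta')-\Gamma(\zeta)-\nabla\Gamma(\zeta)\cdot(\zeta'-\zeta)\big].
\end{equation}
Put $\ell=\min(|\zeta'-\zeta|,\rho)$. The left side is at most $C\ell^2$. If it is not zero, one of the two points has modulus at most $4\rho$, so a piece of length $\ell$ of the segment joining them lies in the disc. Taylor's formula with integral remainder then shows that the bracket is at least $c\ell^2/\rho$. This proves \eqref{breg}.

Let $n$ be the number of $\lambda/4$-exit times $\tau_i$ of $\psi(\mu_j)$. They are stopping times. Apply \eqref{breg} to consecutive ones and use optional stopping, which removes the gradient terms. Since $0\le\Gamma\le\sqrt2$, on the event $\{n\ge i\}$ the conditional expectation of $n-i$ at time $\tau_i$ is at most $C\rho\lambda^{-2}$. With $b=\lceil2C\rho\lambda^{-2}\rceil$, Markov's inequality and induction give $\mathbb P(n\ge lb)\le2^{-l}$. Take $l=\lceil3\log_2(1/\lambda)\rceil$.
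\end{proof}

We can now describe the multipliers $\sigma_j$ at a typical point $x$.

\begin{lemma}\label{typical}
There is a set $X_\delta\subset[0,1)$ of measure at least $1-C\delta$ with the following property. For each $x\in X_\delta$ there is a nonempty set $\Lambda\subset\R$ with $|\Lambda|\le5\delta^{-3}$ such that
\begin{itemize}
\item[(i)] if $|\sigma_j(\xi)|>\delta$, then $\operatorname{dist}(\xi,\Lambda)\le2\delta^{-3}2^j$;
\item[(ii)] for both pairs $(\psi,\rho)$ of Lemma \ref{jump}, every $\xi\in\R$ and every $\lambda\le\delta$ which is a power of $2$,
$$\cN_\lambda\big(\psi(\sigma_j(\xi))\big)\le C\rho\lambda^{-2}\log(1/\lambda).$$
\end{itemize}
\end{lemma}

\begin{proof}
Start with the remainder $h=f$, and go through the dyadic intervals $I\subset[0,1)$ of levels $0,\dots,R$ in order of level. As long as there is a $\theta$ for which $\gamma=|I|^{-1}\int_Ih(u)e(\theta u)\,du$ has modulus greater than $\delta/2$, record the triple $(I,\theta,\gamma)$ and subtract $\gamma e(-\theta u)\one_I$ from $h$. Each step lowers $\|h\|_2^2$ by $|\gamma|^2|I|$. So the process ends, and the recorded triples satisfy
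$$\sum|\gamma|^2|I|\le1,\qquad\sum|I|\le4\delta^{-2}.$$

Discard those $x$ for which $\sum_{I\ni x}|\gamma|^2>1/\delta$. They form a set of measure at most $\delta$. For the other $x$ there are at most $4\delta^{-3}$ triples with $x\in I$, and $\sum_{I\ni x}|\gamma|\le2\delta^{-2}$. Let $\Lambda$ consist of their frequencies together with $0$.

On $I_j(x)$ the function $f$ equals $\sum_{I\supset I_j(x)}\gamma e(-\theta u)$ plus a remainder whose averages against all characters have modulus at most $\delta/2$. So $|\sigma_j(\xi)|>\delta$ implies
$$\sum_{I\supset I_j(x)}\frac{|\gamma|\,2^j}{\pi|\xi-\theta|}>\frac\delta2 .$$
Hence $|\xi-\theta|\le2\delta^{-3}2^j$ for some triple with $I\supset I_j(x)$. This proves (i).

For a recorded triple, $2^j\int_{I_j(x)}f(u)e(\theta u)\,du$ is a martingale on $I$ for $j(I)\le j\le R$. It equals $e(x_0\theta)\sigma_j(\theta)$. Apply Lemma \ref{jump} to it, for both pairs and all dyadic $\lambda\le\delta$, and discard the exceptional sets. Their total measure is at most $4\delta^3\sum|I|\le16\delta$. What is left is $X_\delta$.

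To prove (ii), let $j_1$ be the first index with $|\sigma_{j_1}(\xi)|>\delta$. If there is none, the sequence is zero. Choose a triple with $I\supset I_{j_1}(x)$ and $|\xi-\theta|\le2\delta^{-3}2^{j_1}$. By \eqref{lip},
$$|\psi(\sigma_j(\xi))-\psi(\sigma_j(\theta))|\le\lambda/4\qquad\text{for } j\ge j_2=j_1+\lceil C\log(1/\lambda)\rceil .$$
So the $\lambda$-jumps which begin at or after $j_2$ are $\lambda/2$-jumps of $\psi(\sigma_j(\theta))$, $j\ge j(I)$, and these have been counted. The sequence vanishes before $j_1$, so at most $j_2-j_1+1$ jumps begin earlier. Since $\rho\lambda^{-2}\ge1$, (ii) follows.
\end{proof}

We will use the logarithmic lemma of J. Bourgain \cite[Section 4]{Bo}, in its form without a separation hypothesis. The value of the exponent does not matter here.

\begin{lemma}[Bourgain]\label{bourgain}
Let $\Lambda\subset\R$ be finite, let $\Pi_j$ be the Fourier projection onto $\{\xi:\operatorname{dist}(\xi,\Lambda)\le2^j\}$, and put $\Pi^*F=\sup_j|\Pi_jF|$. Then $\|\Pi^*F\|_2\le C\log^C(2+|\Lambda|)\,\|F\|_2$.
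\end{lemma}

Given $\Lambda$, let $\theta(\xi)$ be a point of $\Lambda$ nearest to $\xi$, and put $d(\xi)=|\xi-\theta(\xi)|$. For $\theta\in\Lambda$ let $G_\theta$ be the Fourier projection of $G$ onto $\{\xi:\theta(\xi)=\theta\}$. The $G_\theta$ are orthogonal and their sum is $G$. The next lemma shows that the small part of $\sigma_j$ is negligible.

\begin{lemma}\label{small}
For $x\in X_\delta$ and $G\in L^2(\R)$ we have $\big\|\max_j|\psi_\delta(\sigma_j)(D)G|\big\|_2\le C\delta^{1/3}\|G\|_2$.
\end{lemma}

\begin{proof}
Assume that $\|G\|_2=1$, and put $a_{j,\theta}=\psi_\delta(\sigma_j(\theta))$. By \eqref{lip} and Lemma \ref{typical}(i), the difference
$$\psi_\delta(\sigma_j(\xi))-a_{j,\theta(\xi)}\one_{\{d(\xi)\le2^j\}}$$
is at most $C\min(\delta,2^{-j}d(\xi))$ in modulus, and it vanishes if $2^{-j}d(\xi)>2\delta^{-3}$. The sum of its squared moduli over $j$ is at most $C\delta^2\log(1/\delta)$. By Plancherel's theorem it remains to estimate $\max_j|\Pi_j\sum_\theta a_{j,\theta}G_\theta|$.

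Let $j_0=0$, and let $j_{l+1}$ be the first $j>j_l$ such that $|a_{j,\theta}-a_{j_l,\theta}|>\delta^3$ for some $\theta$. By Lemma \ref{typical}(ii) the number $n$ of these indices is at most $C\delta^{-9}$. Put $F_l=\sum_\theta a_{j_l,\theta}G_\theta$. The maximum in question is at most
$$\delta^3\sum_\theta\Pi^*G_\theta+\max_l\Pi^*F_l .$$
By Lemma \ref{bourgain} the first term has norm at most $C\delta^3|\Lambda|^{1/2}\log^C(1/\delta)\le C\delta$.

For the second term we use the Rademacher-Menshov argument. The binary expansion of $l$ gives
$$\max_l\Pi^*F_l\le\Pi^*F_0+\sum_{2^s\le n}\Big(\sum_i\big(\Pi^*(F_{(i+1)2^s}-F_{i2^s})\big)^2\Big)^{1/2}.$$
We have $\|F_0\|_2\le4\delta$. By orthogonality,
$$\sum_i\|F_{(i+1)2^s}-F_{i2^s}\|_2^2\le\max_\theta\sum_i|a_{j_{(i+1)2^s},\theta}-a_{j_{i2^s},\theta}|^2 .$$
In the last sum the differences of modulus at most $\delta^5$ contribute at most $n\delta^{10}\le C\delta$. The others have modulus at most $8\delta$, so they fall into $C\log(1/\delta)$ dyadic ranges. By Lemma \ref{typical}(ii) each range contributes at most $C\delta\log(1/\delta)$. Lemma \ref{bourgain} now gives $\|\max_l\Pi^*F_l\|_2\le C\delta^{1/2}\log^C(1/\delta)\le C\delta^{1/3}$.
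\end{proof}

The large part of $\sigma_j$ changes only on a sparse family of intervals. To see this we compare it with martingales, as in \cite{JKRW}.

\begin{lemma}\label{large}
Let $x\in X_\eta$, $\|G\|_2\le\sqrt2$ and $B_j=\Psi_\eta(\sigma_j)(D)G$. There are a family $\cS$ of dyadic subintervals of $[-1,2)$, of levels between $0$ and $R$, and a function $\Delta\ge0$, such that
$$\sum_{K\in\cS}|K|\le C\eta^{-14},\qquad\int_{-1}^2\Delta\le C\eta ,$$
and such that for every $z\in[-1,2)$ and $0\le j\le R$ some $K\in\cS$ containing $z$ has $|B_j(z)-B_{j(K)}(z)|\le\Delta(z)$.
\end{lemma}

\begin{proof}
Let $\E_j$ be the conditional expectation onto the dyadic intervals of level $j$. For $\theta\in\Lambda$ put
$$h_\theta=e(-\theta\,\cdot)G_\theta,\qquad H_{j,\theta}=e(-\theta\,\cdot)\Psi_\eta(\sigma_j)(D)G_\theta,\qquad a_{j,\theta}=\Psi_\eta(\sigma_j(\theta)).$$
Thus $B_j=\sum_\theta e(\theta\,\cdot)H_{j,\theta}$. Dropping the subscript $\theta$, we claim that
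\begin{equation}\label{comp}
\sum_j\sum_{j(K)=j}|K|\sup_K|H_j-a_j\E_jh|^2\le C\eta^{-6}\|h\|_2^2 .
\end{equation}

We have $\widehat{H_j}(\zeta)=\Psi_\eta(\sigma_j(\theta+\zeta))\hat h(\zeta)$, and by Lemma \ref{typical}(i) this vanishes for $|\zeta|>2\eta^{-3}2^j$. Therefore
$$\sum_j\sum_{j(K)=j}|K|\sup_K|H_j-\E_jH_j|^2\le\sum_j4^{-j}\|H_j'\|_2^2\le C\eta^{-6}\|h\|_2^2 .$$
It remains to estimate $\E_j(H_j-a_jh)$. For $l\in\Z$ let $h^l$ and $F^l$ be the Fourier projections of $h$ and of $H_j-a_jh$ onto $2^l\le|\zeta|<2^{l+1}$. By \eqref{lip},
$$\|F^l\|_2\le C\min(1,2^{l-j})\|h^l\|_2 .$$
For $l>j$ write $F^l=P'$ with $\|P\|_2\le2^{-l}\|F^l\|_2$. The Sobolev inequality on intervals of length $2^{-l}$ gives $\sum_{b\in2^{-j}\Z}|P(b)|^2\le C2^{-l}\|F^l\|_2^2$, and hence $\|\E_jF^l\|_2^2\le C2^{j-l}\|F^l\|_2^2$. Altogether
$$\|\E_j(H_j-a_jh)\|_2\le C\sum_l2^{-|j-l|/2}\|h^l\|_2 .$$
Squaring and summing over $j$ proves \eqref{comp}.

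Put $\eps=\eta^4$. Call an interval $K$ of level $j$ \emph{bad} if $\sup_K|H_{j,\theta}-a_{j,\theta}\E_jh_\theta|>\eps$ for some $\theta$. Let $\cS$ consist of the following subintervals of $[-1,2)$, of level at most $R$.
\begin{itemize}
\item The bad intervals and their children. By \eqref{comp} their total length is at most $C\eta^{-14}$.
\item All intervals whose level is $0$ or is an $\eps$-exit time of $(a_{j,\theta})_j$ for some $\theta$. By Lemma \ref{typical}(ii) their total length is at most $C\eta^{-12}$.
\item The intervals $K$ such that, for some $\theta$, $j(K)$ is an $\eps$-exit time of $(\E_jh_\theta(z))_{j}$ for $z\in K$. By the orthogonality of martingale increments their total length is at most $\eps^{-2}\sum_\theta\|h_\theta\|_2^2\le C\eta^{-8}$.
\end{itemize}
Given $z$ and $j$, let $j'\le j$ be the largest level with $I_{j'}(z)\in\cS$. We may assume that $j'<j$. Then neither $I_j(z)$ nor $I_{j'}(z)$ is bad, and none of the exit times above lies in $(j',j]$. Since $|a_{j',\theta}|\le1$, we get
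$$|B_j(z)-B_{j'}(z)|\le\eps\sum_\theta\big(4+2\max_i|\E_ih_\theta(z)|\big)=:\Delta(z).$$
By Doob's inequality, $\int_{-1}^2\Delta\le C\eps|\Lambda|\le C\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Choose $\eta$ with $\frac12e^{-3m}<\eta\le e^{-3m}$. The points outside $\bigcap_{\delta\le\eta}X_\delta$ form a set of measure at most $C\eta$. For them we use $\int A^*\,dz\le3$ and put $\cS_x=\emptyset$. For any other $x$ let $\cS_x$ be the family given by Lemma \ref{large} for $G=g_x(\cdot+x_0)$. By \eqref{split},
$$A^*(g_x;x,z)\le\max_{K\in\cS_x,\ z\in K}A_{j(K)}(g_x;x,z)+\Delta(z)+2\sum_{\delta<\eta}\max_j|\psi_\delta(\sigma_j)(D)G(z)| .$$
By Lemmas \ref{small} and \ref{large}, the last two terms have integral at most $C\eta^{1/3}\le C\alpha\beta$ over $[-1,2)$. Since $C\eta^{-14}\le e^{C_0m}$ for an absolute constant $C_0$, Lemma \ref{sparse} applies to the first term.
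\end{proof}

\section{The $\cZ_k$ factors are pointwise characteristic when $\sum1/p_i<2$}

We first transfer Proposition \ref{model} to dynamical systems.

\begin{proof}[Proof of Theorem \ref{max}]
For $F:[0,1)\to[0,1]$, form $A^*$ with $F$ in place of $f$, and put
$$\widetilde W_F(x)=\sup_{g\in\cG,\ \int g>0}\frac{\int A^*(g;x,z)\,dz}{\varphi(\frac12\int g)} .$$
Split the supremum according to the $l\ge0$ for which $2^{-l-1}<\frac12\int g\le2^{-l}$. Apply Proposition \ref{model} with $\alpha=\int F$, $\beta=2^{-l}$ and nearly extremal functions $g_x$. This gives
\begin{equation}\label{WF}
\int_0^1\widetilde W_F\le C\alpha\sum_{l\ge0}\frac{(l+\log(e/\alpha))^5}{(1+l)^7}\le C\varphi(\alpha).
\end{equation}

Let $P=2^R$. For $\omega\in X$ let $W_R(\omega)$ be the supremum, over all systems $Y$ and all $g:Y\to[0,1]$ with $\int g>0$, of
$$\frac1{\varphi(\int g\,d\nu)}\int\max_{N\le P/4}\frac1N\sum_{n=1}^Nf(T^n\omega)g(S^ny)\,d\nu(y).$$
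This is a lower semicontinuous function of finitely many values $f(T^n\omega)$, so it is measurable. It increases with $R$, and we let $W_f$ be its limit. By monotone convergence it suffices to show that $\int W_R\,d\mu\le C\varphi(\int f\,d\mu)$.

For an integer $0\le s<P$ put
$$D_s(y)=\max_I\frac1{|I|}\sum_{n\in I}f(T^{n-s}\omega)g(S^{n-s}y),$$
where $I$ runs over the dyadic blocks of $\{0,\dots,P-1\}$ which contain $s$. Given $N\le P/4$, consider the blocks whose length lies in $[2N,4N)$. For at least half of the $s$, the block containing $s$ also contains $s+1,\dots,s+N$. Hence
$$\max_{N\le P/4}\frac1N\sum_{n=1}^Nf(T^n\omega)g(S^ny)\le\frac8P\sum_sD_s(y).$$

Put $F_\omega(u)=f(T^{\lfloor Pu\rfloor}\omega)$ on $[0,1)$ and $G_y(v)=g(S^{\lfloor Pv\rfloor}y)$ on $[0,2)$. Form $A^*$ with the function $F_{T^{-s}\omega}$. If $0\le t<P$ is an integer and $t\le Pz<t+\frac12$, then
$$A^*(G_y;s/P,z)\ge\tfrac12D_s(S^{s+t}y).$$
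Integrate in $z$ and $y$, and use the invariance of $\nu$ and Jensen's inequality. We get
$$\int D_s\,d\nu\le4\,\widetilde W_{F_{T^{-s}\omega}}(s/P)\,\varphi\Big(\int g\,d\nu\Big).$$
Thus $W_R(\omega)\le32P^{-1}\sum_s\widetilde W_{F_{T^{-s}\omega}}(s/P)$. By the invariance of $\mu$, \eqref{WF} and Jensen's inequality again,
$$\int W_R\,d\mu\le32\int\!\!\int_0^1\widetilde W_{F_\omega}(x)\,dx\,d\mu(\omega)\le C\varphi\Big(\int f\,d\mu\Big).\qedhere$$
\end{proof}

The next lemma passes to unbounded functions by summing over level sets.

\begin{lemma}\label{pair}
Let $(X,\mu,T)$ be any system and $f\in L\log^7L$. For $\mu$-a.e.\ $x$, every system $(Y,\nu,S)$ and every $g\in L\log^7L$,
$$\sup_N\frac1N\sum_{n=1}^N|f(T^nx)g(S^ny)|<\infty\qquad\text{for $\nu$-a.e.\ }y .$$
If $T$ is ergodic, the set of $x$ can be chosen so that the averages $\frac1N\sum_{n=1}^Nf(T^nx)g(S^ny)$ also converge $\nu$-a.e.
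\end{lemma}

\begin{proof}
Put $E_0=X$ and $E_l=\{|f|>2^{l-1}\}$ for $l\ge1$, and define $E_l'$ in the same way for $g$. Since $\varphi(a)\le C(1+l)^7(a+4^{-l})$, the series $\sum2^l\varphi(\mu(E_l))$ and $\sum2^l\varphi(\nu(E_l'))$ converge. By Theorem \ref{max}, $\sum2^lW_{\one_{E_l}}(x)<\infty$ for a.e.\ $x$. For such $x$ the integral of the supremum is at most
$$\sum_{l,l'}2^{l+l'}W_{\one_{E_l}}(x)\,\varphi(\nu(E'_{l'}))<\infty .$$
Now replace $f$ and $g$ by $f\one_{\{|f|\le2^t\}}$ and $g\one_{\{|g|\le2^t\}}$, where $t\in\mathbb N$. The supremum over $N$ of the change in the averages has integral at most the part of this double series with $\max(l,l')>t$. That part tends to $0$. The averages of the truncations converge by Theorem \ref{known}(a), and the lemma follows.
\end{proof}

We can now prove our first main result.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eps>0$ so that the numbers $q_i=p_i/(1+\eps)$ satisfy $q_i>1$ and $\sum1/q_i<2$. Then choose $\lambda_i\in(1/q_i,1]$ with $\sum\lambda_i\le2$. Let $\cB_0$ be the factor $\cZ_k$ of $X$. For $i\ge1$ let $\cB_i$ be the factor $\cZ_{k+1-i}$ of $Y_i$ if $S_i$ is ergodic, and the whole $\sigma$-algebra otherwise. Put
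$$H_i=(1+|g_i|)^{1+\eps}+\E\big((1+|g_i|)^{1+\eps}\,\big|\,\cB_i\big),\qquad G_i=H_i^{1/\lambda_i}.$$
Then $G_i\ge1$ and $G_i\in L^{\lambda_iq_i}\subset L\log^7L$.

For numbers $b_i\ge1$, the conditions $\lambda_i\le1$ and $\sum\lambda_i\le2$ imply that $\prod b_i^{\lambda_i}$ is at most the product of the two largest $b_i$. Therefore
$$\prod_{i=0}^kH_i(S_i^ny_i)\le\sum_{i<l}G_i(S_i^ny_i)\,G_l(S_l^ny_l).$$
Apply Lemma \ref{pair} to each pair $i<l$. At stage $i$ we remove one null set for $G_i$ in the role of $f$, and $i$ null sets for $G_i$ in the role of $g$. None of these depends on the later systems. It follows that
$$Q=\sup_N\frac1N\sum_{n=1}^N\prod_{i=0}^kH_i(S_i^ny_i)<\infty\qquad\text{u.a.e.}$$

For $t\in\mathbb N$ put $g_i^t=g_i\one_{\{|g_i|\le t\}}$. Then $|g_i^t|\le|g_i|\le H_i$ and $|g_i-g_i^t|\le t^{-\eps}H_i$. So the averages \eqref{avg} are within $(k+1)t^{-\eps}Q$ of the averages of the $g_i^t$, uniformly in $N$. By Theorem \ref{known}(a) the latter converge u.a.e., simultaneously for all $t$. This proves (a).

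Suppose that $\E(g_i|\cB_i)=0$ for some $i$. In position $i$ use the bounded function $g_i^t-\E(g_i^t|\cB_i)$ instead of $g_i^t$. It differs from $g_i$ by $(g_i-g_i^t)-\E(g_i-g_i^t|\cB_i)$, which again has modulus at most $t^{-\eps}H_i$. In the situations of (b) and (c) the new averages tend to $0$ u.a.e.\ by Theorem \ref{known}. Letting $t\to\infty$ proves (b) and (c).
\end{proof}

\section{The return times theorem fails at both endpoints}

In this section $X=Y=\Z_2$ is the group of $2$-adic integers with Haar measure, and $T$ and $S$ are the ergodic map $x\mapsto x+1$. We write
$$\mathcal M(f,g)(x,y)=\sup_N\frac1N\sum_{n=1}^Nf(x+n)g(y+n),$$
and let $J\ge2$ be a power of $2$.

The first construction uses the classical fact that a character can be prescribed almost freely on a lacunary set. The analogous failure for the return times Hilbert series is due to I. Assani; see the introduction of \cite{DLTT}.

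\begin{lemma}\label{end1}
There is $f\ge0$ with $\int f=1$ such that for every $x$ there is a set $B$ of measure at most $3/J$ with $\mathcal M(f,\one_B)(x,y)\ge1/4$ for all $y$.
\end{lemma}

\begin{proof}
Put $H=2^J$, $L=J^H$ and $a_i=iL+J^i$ for $0\le i<H$. Let $f$ equal $L$ on the residue classes $a_i$ modulo $HL$, and $0$ elsewhere. Then $\int f=1$.

Write $x\equiv(i_0-1)L+x'\pmod{HL}$ with $0\le x'<L$. For $1\le r<H$ let $i(r)$ be the residue of $i_0+r$ modulo $H$, and put
$$n_r=(r+1)L+J^{i(r)}-x'.$$
The $n_r$ are distinct, $0<n_r<(r+2)L$, and $f(x+n_r)=L$.

Define $\theta=\sum_{i<H}t_iJ^{-i-1}\in L^{-1}\Z$, where $t_{i(r)}=j-1$ for $2^{j-1}\le r<2^j$ and $1\le j\le J$, and the remaining digit is $0$. For such $r$,
$$\theta(n_r+x')\in\big[\tfrac{j-1}J,\tfrac jJ\big)\pmod1 .$$
In particular $\theta$ has order at least $J$ in $\R/\Z$. The number $\theta y$ is well defined modulo $1$ for $y\in\Z_2$, and the set $B=\{y:\theta y\in[0,2/J)\bmod1\}$ has measure at most $3/J$.

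Given $y$, choose $j$ with $\theta(y-x')+\frac{j-1}J\in[0,\frac1J)$ modulo $1$. Then $y+n_r\in B$ for the $2^{j-1}$ values $r\in[2^{j-1},2^j)$. The average of length $N=2^{j+1}L$ is therefore at least $1/4$.
\end{proof}

The second construction uses a generalized Morse sequence. Among its many scales there is almost always one at which $x$ is in a very special position.

\begin{lemma}\label{end2}
There are a set $A$ of measure at most $1/J$ and a set $X'$ of measure at least $1-1/J$ such that for every $x\in X'$ there is $g\ge0$ with $\int g=1$ and $\mathcal M(\one_A,g)(x,y)\ge1/2$ for all $y$.
\end{lemma}

\begin{proof}
Put $b=2^J$, and let $d_0(x),d_1(x),\dots$ be the digits of $x$ in base $b$. Let $\kappa(0)=0$, and let $\kappa(d)=j$ for $2^{j-1}\le d<2^j$. Choose $L$ with $(1-1/b)^L\le1/J$, and put
$$\xi(x)=\sum_{l<L}\kappa(d_l(x))\pmod J .$$
Let $A$ be one of the $J$ sets $\{\xi=r\}$ which has measure at most $1/J$. Let $X'$ be the set of $x$ with $d_l(x)=0$ for some $l<L$.

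For such $x$ and $l$ put $q=b^l$ and $g=q\one_{q\Z_2}$. Given $y$, choose $1\le n_0\le q$ with $y+n_0\in q\Z_2$. The digit $d=d_l(x+n_0)$ is $0$ or $1$. For $0\le i<b-d$, adding $iq$ to $x+n_0$ changes this digit to $d+i$ and changes no other digit. So there is $1\le j\le J$ such that $x+n_0+iq\in A$ whenever $2^{j-1}\le d+i<2^j$. This gives $2^{j-1}$ terms equal to $q$ in the average of length $N=2^jq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Lemma \ref{pair} gives the pair $(L\log^7L,L\log^7L)$, and hence all $p,q>1$. The pairs with $\max(p,q)=\infty$ lie in the duality range; see \cite[Section 4]{DLTT}. It remains to disprove $(L^1,L^q)$ and $(L^p,L^1)$ for finite $p$ and $q$. We apply the last two lemmas with $J=2^s$, $s\ge1$, and mark the resulting objects with the subscript $s$.

Using Lemma \ref{end1}, put $f=\sum s^{-2}f_s\in L^1$. Given $x$, put $g=\sum s^3\one_{B_s}$, which belongs to $L^q$ for all $q<\infty$. Then $\mathcal M(f,g)(x,y)\ge s/4$ for all $s$ and $y$.

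Using Lemma \ref{end2}, put $f=\sum s^3\one_{A_s}$, which belongs to $L^p$ for all $p<\infty$. By the Borel-Cantelli lemma, a.e.\ $x$ lies in $X'_s$ for all $s\ge s(x)$. Put $g=\sum_{s\ge s(x)}s^{-2}g_s\in L^1$. Then $\mathcal M(f,g)(x,y)\ge s/2$ for all $s\ge s(x)$ and all $y$.

In both cases, for a.e.\ $x$ the averages are unbounded for a.e.\ $y$.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The distal factors $\mathcal A_k$ studied in \cite{AP} contain $\cZ_k$. So they too are pointwise characteristic in the range of Theorem \ref{main}.
\item Taking all but two of the functions equal to $1$ shows that the multiterm theorem fails when one exponent is $1$ and another is finite. The only exponents left undecided are therefore those with $k\ge2$, all $p_i>1$ and $\sum1/p_i\ge2$. We expect the theorem to hold for them, but we have not proved this. Theorem \ref{max} cannot simply be iterated. When $g_1$ is chosen after $x$, nothing ensures that $(x,y_1)$ is a point of the product system at which the functions $W$ of that theorem have their typical size.
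\item We have not tried to optimize the power $7$ of the logarithm. By Lemmas \ref{end1} and \ref{end2}, neither occurrence of $\varphi(t)$ in Theorem \ref{max} can be replaced by a multiple of $t$.
\end{enumerate}

\end{document}
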